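\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\HH}{H^3_1}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\varepsilon}

\title{Anti-de Sitter $3$-manifolds with convex boundary of mixed type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The metric induced on a convex surface in a Lorentzian $3$-manifold may change
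signature. We solve the Weyl problem for such surfaces in anti-de Sitter geometry,
in every genus. A compact strictly convex anti-de Sitter $3$-manifold whose boundary
is not spacelike is shown to be a product $S\times[-1,1]$ with timelike lateral
boundary. We prove that a mixed type metric on the boundary of such a product is
induced by a strictly convex anti-de Sitter metric if and only if its Gaussian
curvature is less than $-1$ and its lightlike singular curvature is positive.
Moreover, the anti-de Sitter metric is unique.
\end{abstract}
\maketitle

\section{Introduction}

A surface in a Lorentzian $3$-manifold is of \emph{mixed type} if it has both
spacelike and timelike points. Its induced metric changes signature along the set
$LD$ of lightlike points, where the curvatures are in general unbounded. This paper
determines which mixed type metrics occur on the boundary of a strictly convex
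anti-de Sitter $3$-manifold, and shows that such a metric determines the manifold.

\subsection{Motivation}

Honda, Saji and Teramoto \cite{HST} attached several invariants to a lightlike point
\emph{of the first kind}, that is, a simple zero of the determinant of the metric at
which the curve $LD$ is spacelike. One of them, the \emph{lightlike singular
curvature} $\kappa_L$, is intrinsic, and they showed that a surface in Minkowski space
is locally convex where $\kappa_L>0$. Thus convexity can be read from the metric even
where it degenerates. The inverse problem of realizing a given mixed type metric was
solved locally by Honda \cite{Honda}, for generic real analytic metrics. These local
realizations are flexible.

The global version is a Weyl problem. In Euclidean space, a metric of positive
curvature on the sphere is induced on a unique ovaloid \cite{Nirenberg,Pogorelov}.
For compact hyperbolic $3$-manifolds with strictly convex boundary, existence is due to
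Labourie \cite{Lab92} and uniqueness to Schlenker \cite{Sch06}. For anti-de Sitter
manifolds with \emph{spacelike} boundary, existence is due to Tamburelli \cite{Tam},
and uniqueness was recently proved by Prosanov, Schlenker and Smith \cite{PSS}.
Convex polyhedra with faces of different causal types in Minkowski and de Sitter
spaces were studied by Schlenker \cite{Sch01}.

Spacelike boundary is a strong restriction: it forces the manifold to be the product
of a closed surface and an interval. It excludes ovaloids, convex tubes around closed
geodesics, and the compact convex parts of multi-black holes \cite{Barbot,BKS}. We treat
all these remaining cases.

\subsection{Statement of results}

Let $\HH\subset\R^4_2$ be the anti-de Sitter $3$-space of curvature $-1$. A subset of
$\HH$ is \emph{convex} if its positive multiples form a convex cone. A compact,
connected, oriented and time-oriented Lorentzian $3$-manifold with smooth non-empty
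boundary is a \emph{strictly convex anti-de Sitter manifold} if its universal cover is
isometric to a convex subset of $\HH$ whose boundary has positive Gaussian curvature
in affine charts.

Let $S$ be a compact connected oriented surface with $\partial S\ne\emptyset$, and let
$M$ be the handlebody $S\times[-1,1]$ with its corners smoothed. Its boundary $\Sigma$
is the disjoint union of
\[
 S^\pm=\operatorname{int}S\times\{\pm1\},\qquad T=\partial S\times(-1,1),\qquad
 LD=\partial S\times\{-1,1\}.
\]
We call $S^\pm$ the \emph{caps} and the components of $T$ the \emph{strips}, and use
the same words for their lifts. A \emph{metric} is a $C^\infty$ symmetric $2$-tensor.

\begin{introtheorem}\label{thm:A}
Let $g$ be a metric on $\partial M$ which is positive definite on $S^\pm$ and Lorentzian
on $T$. Then $g$ is induced by a strictly convex anti-de Sitter metric on $M$ if and
only if
\begin{itemize}
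\item[{\rm(i)}] its Gaussian curvature satisfies $K<-1$ outside $LD$, and
\item[{\rm(ii)}] every point of $LD$ is of the first kind and has $\kappa_L>0$.
\end{itemize}
The anti-de Sitter metric is unique up to diffeomorphisms of $M$ which are the identity
on $\partial M$.
\end{introtheorem}

Both conditions are local. No assumption on causality or on lengths of geodesics is
needed. The prescribed arrangement of the causal types is no restriction either:

\begin{introtheorem}\label{thm:B}
A strictly convex anti-de Sitter manifold whose boundary is not spacelike is
diffeomorphic to $S\times[-1,1]$ for some $S$ as above, in such a way that the spacelike
and the timelike sets of the boundary are $S^+\cup S^-$ and $T$.
\end{introtheorem}

So Theorem~\ref{thm:A} covers everything outside the spacelike case of \cite{Tam,PSS}.
It shows in particular that the extrinsic invariants of \cite{HST} on the boundary, such
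as the lightlike normal curvature, are determined by the whole boundary metric. When $S$
is a disc we obtain the following.

\begin{introcorollary}
A metric on the sphere is induced on an ovaloid in $\HH$ if and only if it is Riemannian
on two open discs with disjoint closures, is Lorentzian on the annulus between them, and
satisfies {\rm(i)} and {\rm(ii)}. The ovaloid is unique up to isometries of $\HH$.
\end{introcorollary}

The proof is by the continuity method, and the main point is compactness. Near $LD$ the
unit normal and the Christoffel symbols blow up, and a bound on the metric does not bound
the differential of an isometric immersion. We write the Gauss and Codazzi equations as a
first order elliptic system which is regular across $LD$. We then combine a Harnack
inequality on the strips with an estimate which uses both caps at once.

Several ideas are taken from earlier work. The transversal field at lightlike points
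comes from \cite{HST,Honda}. The use of isothermal coordinates of the second fundamental
form goes back to Lewy and Heinz \cite{Heinz,Schulz} (cf.\ \cite{Lab89}), and the
treatment of the loss of derivatives to Nirenberg \cite{Nirenberg}. For infinitesimal
rigidity we follow the idea of \cite{PSS}, which is to combine Vekua's index argument
\cite{Vekua} with a generic choice of Killing field along the limit set. The arguments on
invariant convex sets are in the spirit of \cite{Mess,CLT,DGK}.

\subsection{Organization of this paper}

Section~\ref{sec:metric} shows that the relevant space of metrics is simply connected.
Section~\ref{sec:convex} describes convex surfaces and proves Theorem~\ref{thm:B}. Local
and global compactness are proved in Sections~\ref{sec:local} and~\ref{sec:global}, and
infinitesimal rigidity in Section~\ref{sec:rigid}. Section~\ref{sec:proof} completes the
proof of Theorem~\ref{thm:A}.

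\section{Elliptic metrics}\label{sec:metric}

For a metric $E\,du^2+2F\,du\,dv+G\,dv^2$ put $\lambda=EG-F^2$ and $\hat K=\lambda^2K$.
Changes of coordinates multiply these by positive factors, and after fixing an area form
we regard them as functions. By Brioschi's formula, $\hat K$ is a polynomial in the
$2$-jet of the metric. At a point where $F=G=0$ it equals
$E\,(G_u^2+G_v(E_v-2F_u))/4$ (cf.\ \cite[Section 5]{HST}).

\begin{definition}
A metric on $\Sigma$ is \emph{elliptic} if it is positive definite on $S^\pm$ and
Lorentzian on $T$, and $\hat K+\lambda^2<0$ everywhere.
\end{definition}

At a lightlike point this inequality forces $E\neq0$ and $G_v\ne0$, so the point is of the
first kind. In \emph{adapted} coordinates, where $F=G=0$ on the $u$-axis, we have
$\hat K=EE_vG_v/4$ and $\kappa_L=-E_v/(2E\sqrt[3]{G_v})$ on that axis. Hence ellipticity is
equivalent to (i) and (ii) of Theorem~\ref{thm:A}.

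\subsection{Time functions}

\begin{lemma}\label{lem:time}
Let $A$ be a compact annulus whose interior is timelike with $K<0$, and whose boundary
consists of lightlike points of the first kind. Then $A$ has a \emph{time function}, that
is, a function onto $[-1,1]$ without critical points, equal to $\pm1$ on the boundary
circles, whose level curves are spacelike.
\end{lemma}

\begin{proof}
Remove thin collars bounded by spacelike circles, and call the rest $A'$. Regard its
boundary circles as lower and upper. Choose null vector fields $L_1,L_2$ with
$g(L_1,L_2)=-1$ which point inward along the lower circle. Orient $A'$ by $(L_1,L_2)$, and
orient its core like the lower boundary. Write $\nabla L_1=\omega L_1$, and put
$H(c)=\int_c\omega$ for a curve $c$ parallel to the core. Since $d\omega=-K\,dA$, the number
$H(c)$ decreases as $c$ moves upward. It is unchanged if $L_1$ and $L_2$ are exchanged, and
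it changes sign if $A'$ is turned upside down.

Suppose that there are closed null curves. They are parallel to the core and pairwise
disjoint, so there are a lowest one $c_-$ and a highest one $c_+$. We may assume that $c_-$
is tangent to $L_1$. By the Poincar\'e--Bendixson theorem, $L_2$ points upward along $c_-$,
and the integral curves of $L_1$ below $c_-$ spiral towards it. Using a suitable affine
parameter $y$ along $L_2$, we write the metric near $c_-=\{y=0\}$ as
$Q\,d\vartheta^2-2\,d\vartheta\,dy$. Here $Q(\vartheta,0)=0$, $Q_{yy}=2K<0$ and
$H(c_-)=\frac12\int Q_y(\vartheta,0)\,d\vartheta$. For $y<0$ the integral curves of $L_1$
satisfy $dy/d\vartheta=Q/2<Q_y(\vartheta,0)\,y/2$. So the return map sends $y$ below
$e^{H(c_-)}y$. As it moves $y$ upward, $H(c_-)<0$. By symmetry $H(c_+)>0$, a contradiction.

Hence all null curves cross $A'$. Projecting along them to the lower circle, we identify
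$A'$ conformally with a domain $0\le t\le t_1(\vartheta)$, $|t_1'|<1$, in the flat cylinder
$d\vartheta^2-dt^2$. The function $t/t_1(\vartheta)$ has timelike gradient. A sum of suitable
non-decreasing functions of it and of the two collar coordinates is a time function.
\end{proof}

Let $\tau$ be the $[-1,1]$-coordinate on $\overline T$, extended to a collar coordinate with
$|\tau|\le2$. Denote by $\mathcal E$ the set of elliptic metrics for which $\tau$ is a time
function, with the $C^\infty$ topology. By Lemma~\ref{lem:time}, every elliptic metric is
carried into $\mathcal E$ by an isotopy of $\Sigma$. Following the curves orthogonal to the
levels of $\tau$, we write $g\in\mathcal E$ on $\{|\tau|\le 2\}$ as
\begin{equation}\label{eq:orth}
 g=E\,d\vartheta^2+G\,d\tau^2,\qquad E>0,\quad G/(\tau^2-1)>0,\qquad
 \tau E_\tau<0\ \text{ on }LD.
\end{equation}
The function $G/(\tau^2-1)$ is smooth, and $\vartheta$ depends continuously on $g$.

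\subsection{The space of elliptic metrics}

\begin{proposition}\label{prop:contract}
Every continuous map from the boundary of a ball to $\mathcal E$ extends to the ball.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be defined like $\mathcal E$, with the condition $\hat K+\lambda^2<0$ replaced
by $d\lambda\ne0$ on $LD$. Let $\varpi$ be a $1$-form equal to $d\tau$ near $\overline T$. On a
compact family in $\mathcal P$, the metrics $m=g+C\varpi^2$ are Riemannian for large $C$.
Conversely, for a Riemannian $m$, we have $m-C\varpi^2\in\mathcal P$ exactly when
$1-C|\varpi|_m^2$ is positive on $S^\pm$ and negative on $T$, with simple zeros on $LD$. This
condition is convex in the dual metric of $m$. So the given map extends to a map into
$\mathcal P$.

For $g\in\mathcal P$, the metric $e^{2w}g$ is elliptic if and only if
\begin{equation}\label{eq:conf}
 \lambda^2(\Delta w-K-e^{2w})>0 .
\end{equation}
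The left side is smooth, and the condition is open in $g$ and convex in $w$. By a partition
of unity on the ball, with $w=0$ near its boundary, it suffices to solve \eqref{eq:conf} for
each $g$. If $\lambda^2\Delta w_0>0$, then $C_1w_0-C_2$ is a solution for $C_2\gg C_1\gg1$.

To find $w_0$, put $P=\lambda^2g^{-1}(d\tau,d\tau)$ and $Q=\lambda^2\Delta\tau$. In orthogonal
coordinates $P=E^2G$, and $Q=-E^2G_\tau/2$ on $LD$. So $P$ has the sign of $\tau^2-1$, and
$\tau Q<0$ on $LD$. Define $\varphi(\tau)$ for $|\tau|<2$ by $\varphi'=-\tau e^{-R\phi}$, where
$\phi'=\tau(\tau^2-1)/(4-\tau^2)^2$ and $R>0$. It extends smoothly to $\Sigma$ by constants, and
\[
 e^{R\phi}\lambda^2\Delta\varphi=R\tau\phi'P-P-\tau Q .
\]
The first term is non-negative and tends to infinity as $|\tau|\to2$. It vanishes only for
$\tau=0,\pm1$, where $-P-\tau Q>0$. So the sum is positive for large $R$. Finally add to
$\varphi$ a small multiple of a function which is compactly supported in the caps and strictly
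subharmonic on the complement of $\{|\tau|<2\}$.
\end{proof}

\section{Convex surfaces in anti-de Sitter space}\label{sec:convex}

Identify $\R^4_2$ with the space $V$ of real $2\times2$ matrices, with $\inner xx=-\det x$.
Then $\HH=SL(2,\R)$. We write $|\cdot|$ for a Euclidean norm or the associated operator norm,
and put $U(x,y)=-\inner xy$. On $\HH$ this is $\frac12\tr(xy^{-1})$. The group
$\GG=SO_0(2,2)$ consists of the maps $x\mapsto AxB^{-1}$ with $A,B\in SL(2,\R)$. A homomorphism
$\rho$ into $\GG$ therefore has two components $\rho_L,\rho_R$ in $PSL(2,\R)$. A tangent vector
$v$ at $x$ is future timelike if $X=vx^{-1}$, or equivalently $X=x^{-1}v$, is timelike with
$X_{12}>0>X_{21}$. We put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

Let $f$ be an immersion of an oriented surface into $\HH$, with induced metric $g$. In positive
coordinates $(u^1,u^2)$, define $n$ and $h$ by
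\[
 \inner n{\cdot}=\vol(f,f_1,f_2,\cdot),\qquad h_{ij}=\inner n{f_{ij}},
\]
where $\vol$ is the volume form of $V$. Then $\inner nn=-\lambda$, and outside $LD$
\begin{equation}\label{eq:gaussformula}
 f_{ij}=g_{ij}f+\Gamma^k_{ij}f_k-\lambda^{-1}h_{ij}n .
\end{equation}
Write $U_a=U(f,a)$ for $a\in V$. The Gauss equation and \eqref{eq:gaussformula} give
\begin{equation}\label{eq:basic}
 \det h=-(\hat K+\lambda^2),\qquad \lambda(\nabla^2U_a-U_a\,g)=\inner na\,h .
\end{equation}
The operator $\lambda\nabla^2$ has smooth coefficients, and \eqref{eq:basic} holds on $LD$ as
well. The boundary of the universal cover of a strictly convex manifold, suitably oriented,
satisfies $h>0$ and
\begin{equation}\label{eq:C}
 \inner{n(x)}{f(y)}>0\qquad\text{for all }x\ne y .
\end{equation}
In particular, (i) and (ii) of Theorem~\ref{thm:A} are necessary.

Suppose $h>0$. In adapted coordinates we have $n=\pm\sqrt E f_v$ on $LD$
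\cite[Lemma 4.3]{HST}, and so $h_{22}=\pm\sqrt E\,G_v/2$. Hence
\begin{equation}\label{eq:Z}
 n=df(Z)\quad\text{on }LD,\qquad Z=\operatorname{sgn}(G_v)\sqrt E\,\partial_v .
\end{equation}
The vector $Z$ is determined by $g$ and points to the spacelike side. Call a spacelike
component \emph{future} or \emph{past} according to the direction of $n$. By \eqref{eq:Z} and
Lemma~\ref{lem:time}, a timelike annulus joins a future component to a past one.

\subsection{The Gauss maps}

As in \cite{Mess,KS}, put $N_L=nf^{-1}$ and $N_R=f^{-1}n$. They take values in
$\mathfrak{sl}(2,\R)$. The rays in its future cone, and those in its past cone, form two copies
of the hyperbolic plane, whose boundaries are identified with $\R P^1$ by taking the image of a
nilpotent matrix.

\begin{lemma}\label{lem:gauss}
Let $f$ be an immersion with $h>0$ and \eqref{eq:C}, equivariant under a free, proper and
cocompact action of a group $\Gamma$. Then there is at most one future and one past component.
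Each of $\R_+N_L$ and $\R_+N_R$ maps such a component diffeomorphically onto a hyperbolic plane.
The action of $\Gamma$ on this plane is convex cocompact, and the boundary of the component is
mapped onto the domain of discontinuity.
\end{lemma}

\begin{proof}
For $A=f(y)f(x)^{-1}$ we have $\inner{n(x)}{f(y)}=\inner{N_L(x)}A$ and
$\inner{n(y)}{f(x)}=-\inner{N_L(y)}A$. So \eqref{eq:C} shows that $\R_+N_L$ is injective. On the
spacelike set, the differential of the unit Gauss map is the sum of the shape operator $B$ and a
rotation by a right angle, and has determinant $1+\det B=-K$. Hence
$\det(N_L,\partial_1N_L,\partial_2N_L)=\pm\hat K\ne0$, also on $LD$ by continuity. So $\R_+N_L$
is an open embedding of the closure of a component into a closed Klein disc, and it sends $LD$
to the circle. By cocompactness the pulled back hyperbolic metric is complete, so the image
contains the open disc. The assertions follow, and $N_R$ is treated in the same way.
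\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
All lightlike points of the boundary are of the first kind. A timelike component carries a line
field transverse to its boundary, so it is an annulus or a torus. A Lorentzian torus has
$\int K\,dA=0$, so only annuli occur, and by hypothesis there is at least one. By
Lemma~\ref{lem:gauss}, applied to the boundary of the universal cover, there are exactly one
future and one past component, and both are homotopy equivalent to the manifold. Let $S$ be the
closure of the future one. If $S$ is a disc, the manifold is a convex ball. Otherwise, being
irreducible, it is $S\times[-1,1]$ with $S=S\times\{1\}$, by \cite[Theorem 10.2]{Hempel}. The
annuli are collars of the boundary circles of the complement of $S$.
\end{proof}

From now on $\Gamma=\pi_1(M)$, a free group, and $\hat\Sigma$ is the boundary of the universal
cover of $M$. It is a connected surface.

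\begin{definition}
A \emph{convex pair} $(\rho,f)$ consists of a homomorphism $\rho:\Gamma\to\GG$ and a
$\rho$-equivariant immersion $f:\hat\Sigma\to\HH$ which satisfies $h>0$ and \eqref{eq:C}, induces
an elliptic metric on $\Sigma$, and for which $S^+$ is future. Two pairs are \emph{congruent} if
they differ by an element of $\GG$.
\end{definition}

\subsection{The limit set}

We call a faithful convex cocompact representation $\Gamma\to PSL(2,\R)$ \emph{Schottky},
allowing $\Gamma$ to be trivial or cyclic. By Lemma~\ref{lem:gauss}, both components of a convex
pair are Schottky and uniformize $S$. We use the following classical facts
\cite{Ahlfors,Beardon,Sullivan}.

\begin{fact}\label{fact}
Let $\sigma$ be Schottky, and let $\xi\mapsto\xi_\sigma$ be the equivariant homeomorphism from
$\partial\Gamma$ onto its limit set in $\R P^1$.
\begin{itemize}
\item[{\rm(a)}] Nearby representations are Schottky, and $\xi_\sigma$ is continuous in
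$(\xi,\sigma)$. If $\sigma_j\to\sigma$, $\gamma_j\to\xi$ and $\gamma_j^{-1}\to\eta$, then
$\sigma_j(\gamma_j)$ converges projectively to the matrix with image $\xi_\sigma$ and kernel
$\eta_\sigma$.
\item[{\rm(b)}] The norm $|\sigma(\gamma)|$ grows exponentially with the word length. If
$\gamma_j\to\xi$ along a geodesic ray, then $\sigma(\gamma_j)^{-1}$ contracts the vectors of
$\xi_\sigma$ to zero. The limit set has Hausdorff dimension less than $1$.
\item[{\rm(c)}] For every first order variation $\dot\sigma$ there is a vector field $v$ on
$\R P^1$, H\"older continuous with every exponent less than $1$, such that
$\sigma(\gamma)^*v=v+\sigma(\gamma)^{-1}\dot\sigma(\gamma)$ for all $\gamma$. (It is the
derivative of the conjugating quasiconformal maps.)
\item[{\rm(d)}] The Schottky representations which uniformize $S$ with a given marking and
orientation form a connected set.
\end{itemize}
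\end{fact}

Suppose that $\rho_L,\rho_R$ are Schottky. For $\xi\in\partial\Gamma$, let $\hat\xi\in V$ be a
matrix of norm $1$ with image $\xi_L$ and kernel $\xi_R$. It is a null vector, defined up to
sign. For $x\in\HH$, we have $\inner x{\hat\xi}=0$ exactly when $x\xi_R=\xi_L$. Also
$\inner{\hat\xi}{\hat\eta}\ne0$ for $\xi\ne\eta$. By (a), if $\rho_j\to\rho$, $\gamma_j\to\xi$ and
$\gamma_j^{-1}\to\eta$, then along a subsequence
\begin{equation}\label{eq:rankone}
 \rho_j(\gamma_j)/|\rho_j(\gamma_j)|\longrightarrow c\,\inner{\,\cdot\,}{\hat\eta}\,\hat\xi,
 \qquad c\ne0 .
\end{equation}
Call $\rho$ \emph{admissible} if the signs are chosen continuously so that $\rho(\Gamma)$ permutes
the rays $\R_+\hat\xi$, and $\inner{\hat\xi}{\hat\eta}<0$ for $\xi\ne\eta$. Let $\Lambda$ be the
union of these rays, and put
$\mathcal D=\{x\in V: \inner x{\hat\xi}<0\text{ for all }\xi\}$.

\begin{lemma}\label{lem:proper}
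Let $\rho$ be admissible. For $x,y$ in a compact subset of $\mathcal D$ and all but finitely many
$\gamma$, the number $U(x,\rho(\gamma)y)/|\rho(\gamma)|$ lies between positive constants. In
particular $\Gamma$ acts properly on $\mathcal D\cap\HH$. The action is cocompact on
$\mathcal K\cap\HH$ for every invariant closed cone $\mathcal K$ contained in
$\{0\}\cup\Lambda\cup\R_+(\mathcal D\cap\HH)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rankone}, $\rho(\gamma)y/|\rho(\gamma)|$ accumulates only at non-zero multiples of the
$\hat\xi$. These are positive multiples, since they lie in $\overline{\mathcal D}$. This gives the
first assertion. Fix $p\in\mathcal D$, and in each orbit in $\mathcal K\cap\HH$ choose a point
minimizing $U(p,\cdot)$. If these points are unbounded, their directions accumulate at some
$\hat\xi$. Then $U(p,\rho(\gamma)\hat\xi)\ge U(p,\hat\xi)>0$ for all $\gamma$, contrary to
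Fact~\ref{fact}(b).
\end{proof}

\begin{proposition}\label{prop:domain}
If $(\rho,f)$ is a convex pair, then $\rho$ is admissible, with
\begin{equation}\label{eq:signs}
 \inner{f(x)}{\hat\xi}<0<\inner{n(x)}{\hat\xi}\qquad(x\in\hat\Sigma,\ \xi\in\partial\Gamma).
\end{equation}
Moreover, $f$ is an embedding onto the boundary of a convex set $\Omega\subset\mathcal D\cap\HH$,
on which $\Gamma$ acts properly and cocompactly. The identification of $\Sigma$ with
$\partial\Omega/\Gamma$ extends to a diffeomorphism $M\to\Omega/\Gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:C} and \eqref{eq:rankone}, the product $\inner{n(x)}{\hat\xi}\inner{f(y)}{\hat\eta}$
does not change sign. The values of $f$ span $V$, and so do those of $n$. Hence neither
$\inner n{\hat\xi}$ nor $\inner f{\hat\xi}$ changes sign, for any $\xi$, and their zeros are
critical points. At a zero of the first, $\hat\xi$ is orthogonal to $n$ and $dn$, and so it is
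proportional to $f$, which is absurd. At a zero of the second, $n$ is proportional to $\hat\xi$.
Then the point is lightlike and $N_L$ has image $\xi_L$, contrary to Lemma~\ref{lem:gauss}. So
there are no zeros. Choose the signs so that $\inner n{\hat\xi}>0$.

The closed convex cone $\mathcal K=\{a:\inner{n(x)}a\ge0\text{ for all }x\}$ contains no line and
has interior points. Its boundary rays form a sphere, in which $\R_+f$ is an open embedding. By
\eqref{eq:rankone}, the closure of the image is obtained by adding the rays of $\Lambda$. These
form a compact totally disconnected set, which does not separate the sphere. Hence
$\partial\mathcal K=\{0\}\cup\Lambda\cup\R_+f(\hat\Sigma)$.

The set $\{\inner aa>0\}$ is connected, symmetric and disjoint from $\partial\mathcal K$, so it
misses $\mathcal K$. Therefore $\inner aa<0$ in the interior of $\mathcal K$. Applying
$\inner aa\le0$ to $a+s\hat\xi$ with $s\to\infty$, we get $\inner\cdot{\hat\xi}\le0$ on
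$\mathcal K$, with strict inequality in the interior. This proves admissibility and
\eqref{eq:signs}. It also shows that $\Omega=\mathcal K\cap\HH$ is convex and contained in
$\mathcal D$, so Lemma~\ref{lem:proper} applies. Finally, $\Omega/\Gamma$ is irreducible with
fundamental group $\Gamma$. The meridians of $M$ bound disjoint discs in it by Dehn's lemma, and
these cut it into a ball.
\end{proof}

Thus strictly convex anti-de Sitter metrics on $M$ inducing a given elliptic metric, up to
diffeomorphisms fixing the boundary, correspond to congruence classes of convex pairs inducing it.
Note that $U>-1$ on $\Omega\times\Omega$, since the sum of two points of $\Omega$ has negative
square norm.

\begin{lemma}\label{lem:openclosed}
Let $\rho_j\to\rho$, and let $f_j\to f$ be a locally $C^2$-convergent sequence of
$\rho_j$-equivariant immersions whose limit is an immersion with $h>0$. If $(\rho,f)$ is a convex
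pair, then $f_j$ satisfies \eqref{eq:C} for large $j$. If the $(\rho_j,f_j)$ are convex pairs, then
$f$ satisfies \eqref{eq:C}.
\end{lemma}

\begin{proof}
Since $h>0$, the inequality \eqref{eq:C} holds for $f_j$ in a fixed neighborhood of the diagonal,
over a compact set. The complement of the diagonal is connected. So for the first assertion it
suffices to exclude $\inner{n_j(x_j)}{\rho_j(\gamma_j)f_j(y_j)}=0$, with $x_j,y_j$ in a compact set
and $x_j\neq\gamma_jy_j$. For bounded $\gamma_j$ this is excluded by \eqref{eq:C} for $f$. For
unbounded $\gamma_j$ it is excluded by \eqref{eq:rankone} and \eqref{eq:signs}.

In the second case $\inner{n(x)}{f(y)}\ge0$. A zero with $x\ne y$ is a minimum in both variables,
so $f(x)=f(y)$ and $n(x)\in\R_+n(y)$. Then $f_j$ maps disjoint neighborhoods of $x$ and $y$ onto
graphs over a common disc, both on the lower boundary of the convex set $\Omega_j$. These graphs
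coincide, contrary to the injectivity of $f_j$.
\end{proof}

\section{Compactness across lightlike points}\label{sec:local}

In this section and the next, $(\rho_j,f_j)$ are convex pairs whose metrics $g_j$ converge in
$\mathcal E$ to $g$. Constants do not depend on $j$, and we often omit this index.

\begin{proposition}\label{prop:local}
If $f_j$ is uniformly bounded on an open set $X\subset\hat\Sigma$, then a subsequence converges in
$C^\infty_{\rm loc}(X)$ to an immersion with $h>0$.
\end{proposition}

\subsection{A regular first order system}

We work on a small coordinate disc which is either centered on $LD$ or at positive distance from
it. Call a function \emph{intrinsic} if it is determined by $g_j$, is smooth, and converges
smoothly as $j\to\infty$. A bounded quotient of an intrinsic function by a power of $\lambda$ is
intrinsic, because $LD$ is fixed and $d\lambda\ne0$ there.

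In the first case extend the field $Z$ of \eqref{eq:Z} to an intrinsic field without zeros. In the
second case put $Z=0$. Define $\psi$ by $n=df(Z)+\lambda\psi$. Then
\[
 \inner\psi f=0,\quad \lambda\inner\psi{f_i}=-g(Z,\partial_i),\quad
 \lambda^2\inner\psi\psi=g(Z,Z)-\lambda,\quad \inner n\psi=-1 .
\]
So $\mathcal F=(f,f_1,f_2,\psi)$ is a frame of volume $-1$ whose Gram matrix is intrinsic.

Put $k=\sqrt{\det h}$, which is intrinsic by \eqref{eq:basic}. In
$h_{il}=\inner{f_{il}}{df(Z)}+\lambda\inner{f_{il}}\psi$ the first term is intrinsic. So there is an
intrinsic positive definite matrix $m$ with $\det m=k^2$ and $m=h$ on $LD$. Write
\[
 h=m+\lambda b,\qquad \beta_i=b_{il}\,du^l,\qquad D=-\det b,\qquad
 \Xi=(du^1,du^2,\beta_1,\beta_2).
\]
Then $b_{il}-\inner{f_{il}}\psi$ is intrinsic. Hence $\mathcal F^{-1}d\mathcal F$ is linear in $\Xi$
with intrinsic coefficients. Modulo intrinsic multiples of $du^1,du^2$, we have $df_i\equiv-\beta_in$
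and $\inner{d\psi}n\equiv-Z^l\beta_l$. Differentiating $\inner\psi{df_i}$, we obtain
\begin{equation}\label{eq:codazzi}
 d\beta_i\equiv Z^l\beta_l\wedge\beta_i,\qquad
 d(Z^1\beta_2-Z^2\beta_1)\equiv|Z|^2\beta_1\wedge\beta_2 ,
\end{equation}
modulo intrinsic multiples of $du^1\wedge du^2$ and of the forms $du^p\wedge\beta_q$.

Let $*$ be the Hodge operator of $h$, and regard $du$ and $\beta$ as columns. Then
\begin{equation}\label{eq:star}
 *du=k^{-1}J(m\,du+\lambda\beta),\qquad *\beta=-k^{-1}mJ\beta .
\end{equation}
The first formula is the definition of $*$. The second follows from it outside $LD$, since $*^2=-1$
and $(Jm)^2=-k^2$, and so holds everywhere. By \eqref{eq:codazzi} and \eqref{eq:star},
\begin{equation}\label{eq:system}
 d\Xi\ \text{ and }\ d{*\Xi}\ \text{ are quadratic in $\Xi$, with intrinsic coefficients.}
\end{equation}
In isothermal coordinates of $h$, this is an elliptic system with constant principal part. So a local
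bound on $\Xi$ in these coordinates gives local bounds on all its derivatives. From \eqref{eq:star}
and $\det h=\det m$ we also get
\begin{gather}
 \textstyle\sum du^i\wedge*du^i=k^{-1}\tr h\;du^1\wedge du^2,\qquad
 \sum\beta_i\wedge*\beta_i=-k^{-1}\tr m\;\beta_1\wedge\beta_2,\label{eq:energy}\\
 D\ge0,\qquad \tr(m^{-1}h)=2+\lambda^2D/k^2,\qquad |b|\le C(|\lambda|D+\sqrt D).\label{eq:D}
\end{gather}

\subsection{Proof of Proposition~\ref{prop:local}}

Take a disc as above with closure in $X$.

\emph{Step 1: the surfaces do not flatten.} Choose $v_1,\dots,v_4$ in the image of the closed disc
with $|\vol(v_1,\dots,v_4)|=\delta^4$ maximal. A volume preserving linear map takes them to $\delta$
times a Euclidean orthonormal basis, and then $|f|\le2\delta$ on the disc. The form
$\sqrt k\,du^1du^2$ is unchanged by this map. It equals $|f|^2\kappa^{1/4}dA$, where $\kappa$ and $dA$
are the extrinsic curvature and the area element of the convex surface $f/|f|$ in the round
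$3$-sphere. That surface and its polar have area at most $4\pi$. So H\"older's inequality gives
$\int\sqrt k\,du^1du^2\le16\pi\delta^2$, and $\delta\ge c>0$. The $v_i$ are bounded and
$\inner n{v_i}\ge0$. Hence the bounded vector $a=\sum v_i$ satisfies
$\inner na\ge c|n|\ge c'\sqrt{|\lambda|}$.

\emph{Step 2: the energy is bounded.} Multiply the trace of the second equation of \eqref{eq:basic} by
a cutoff function and integrate by parts. Since $U_a$ is bounded, $\sqrt{|\lambda|}\tr h$ has bounded
integral on compact subsets. By \eqref{eq:D}, so has $|\lambda|^{5/2}D$. On a disc centered on $LD$,
multiply the second equation of \eqref{eq:codazzi} by $\chi^3$, where $0\le\chi\le1$ is a cutoff
function. With \eqref{eq:D} and Young's inequality, this gives
\[
 \int\chi^3D\le C\int\chi^2\bigl(1+|\lambda|D+\sqrt D\bigr)
 \le\frac12\int\chi^3D+C'\int_{\operatorname{supp}\chi}\bigl(1+|\lambda|^3D\bigr).
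\]
So in both cases $\int D\le C$ on a smaller closed disc $\Delta$. By \eqref{eq:energy} and
\eqref{eq:D}, the conformally invariant $L^2$ norm of $\Xi$ on $\Delta$ is bounded.

\emph{Step 3: there is no concentration.} Let $\phi_j$ be the $h_j$-conformal diffeomorphism from the
closed unit disc $\overline{\mathbb D}$ onto $\Delta$, normalized at three boundary points. Its
Dirichlet energy is bounded. By the Courant--Lebesgue lemma \cite{Schulz}, a subsequence converges
uniformly to a map $\phi$ onto $\Delta$ which sends boundary to boundary. Pull $\Xi_j$ back by $\phi_j$.

Suppose that $\max(1-|z|)|\Xi_j|$ is unbounded. Rescaling at the maximum points and using
\eqref{eq:system}, we obtain a non-zero limit $\Xi$ on the plane, with finite $L^2$ norm. The rescaled
maps $\phi_j$ converge to a constant, so $du=0$ in the limit. Then \eqref{eq:star} gives
$\lambda\beta=0$, so the constant is a point of $LD$, where $Z\ne0$. By \eqref{eq:codazzi} and
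\eqref{eq:energy},
\[
 d(Z^1\beta_2-Z^2\beta_1)=-c\,|\beta|^2dA,\qquad c>0 .
\]
Integrate against a cutoff function which falls from $1$ to $0$ in $R\le|z|\le2R$. The left side is at
most $C\|\beta\|_{L^2(|z|\ge R)}$ in absolute value, which tends to $0$ as $R\to\infty$. So $\beta=0$, a
contradiction.

Therefore, along a subsequence, $\Xi_j$ and $\phi_j$ converge in $C^\infty_{\rm loc}(\mathbb D)$. So do
the frames $A_j\mathcal F_j\circ\phi_j$, for suitable $A_j\in\GG$.

\emph{Step 4: the limit is not degenerate.} Suppose that the Jacobian of $\phi$ vanishes at $z_0$. Choose
an affine chart in which the limit tangent plane at $z_0$ is horizontal. Near $z_0$ the surfaces $A_jf_j$
are locally graphs $\varphi(x,y)$. The function $\varrho=(\det D^2\varphi)^{1/2}$ is $k$ times a smooth
positive function of the frame, so it converges to a positive function of $z$. Since $D^2\varphi$ is
conformal to $h$, we have $\varrho\,{*dx}=\pm d\varphi_y$ and $\varrho\,{*dy}=\mp d\varphi_x$. So each
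linear combination $w$ of $x,y$ satisfies $d(\varrho\,{*dw})=0$, and this passes to the limit.

Some non-trivial combination $w$ has a critical point at $z_0$ in the limit, although it has none near
$z_0$ for finite $j$. By \cite{HW}, a critical point of a non-constant solution is isolated and has
non-zero index, so it persists under perturbation. Hence the limit $w$ is constant near $z_0$, and the
Jacobian vanishes near $z_0$. Its zero set is thus open and closed. It is not all of $\mathbb D$, by
Sard's theorem, since $\phi(\mathbb D)$ contains the interior of $\Delta$.

So $\phi$ is a local diffeomorphism, and $A_jf_j$ converges smoothly in the interior of $\Delta$. The limit
has $h\ge0$ and $\det h=k^2$, so $h>0$ and its values span $V$. Since $f_j$ is bounded, $A_j^{-1}$ is
bounded. A diagonal argument finishes the proof. \qed

\section{Behavior of convex surfaces in the large}\label{sec:global}

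\begin{theorem}\label{thm:compact}
After applying elements of $\GG$, a subsequence of $(\rho_j,f_j)$ converges smoothly to a convex pair with
metric $g$.
\end{theorem}

The points of $\Omega_j$ are denoted by $a$. Since $\inner na\ge0$, equation \eqref{eq:basic} gives
\begin{equation}\label{eq:hess}
 \nabla^2U_a\ge U_a\,g\ \text{ on the caps},\qquad \nabla^2U_a\le U_a\,g\ \text{ on the strips}.
\end{equation}

\subsection{Estimates near the strips}

\begin{lemma}\label{lem:harnack}
There is $\delta>0$ with the following properties, where $w=1+U_a>0$ and the constants do not depend on
$a\in\Omega_j$.
\begin{itemize}
\item[{\rm(a)}] If $X$ is a compact subset of a component of $\{|\tau|\le1+\delta\}$ in $\hat\Sigma$, and
$x_0$ is a point of that component with $\tau=0$, then $\sup_Xw\le C(1+w(x_0))$.
\item[{\rm(b)}] If $X$ is a compact subset of a closed cap in $\hat\Sigma$, there is a compact subset $Y$ of
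its boundary such that $\sup_Xw\le C(1+\sup_Yw)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the coordinates \eqref{eq:orth}. On a null geodesic in a strip, with affine parameter $s$, the quantity
$P=E\,d\vartheta/ds$ satisfies
\[
 d\log|P|=\tfrac12\,\partial_\vartheta\log(E/|G|)\,d\vartheta .
\]
The coefficient is bounded, and $|d\vartheta/d\tau|=\sqrt{|G|/E}$. So, after scaling, $ds$ is comparable to
$\sqrt{1-\tau^2}\,d\tau$ along the whole geodesic. By \eqref{eq:hess}, $w$ is a positive concave function of
$s$. Hence its supremum on the geodesic is at most $C$ times its value at any point with $|\tau|\le1/2$. Two
points of this band at bounded distance are joined in the band by boundedly many null segments. This proves
(a) on the closed strip.

Next consider, say, the upper cap. Put $u=\vartheta-\vartheta_0$, $v=\tau-1$ and
$\varphi=2\delta(1-u^2)-v$. The field $W=\partial_u-4\delta u\,\partial_v$ spans $\ker d\varphi$. We have
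$\Gamma^v_{uu}=-E_v/2G\ge c/v$ and $\Gamma^v_{vv}>0$ for small $v>0$, and the other Christoffel symbols are
bounded. So, for small $\delta$, we have $\nabla^2\varphi(W,W)\ge1$ on $\{v>0,\ \varphi\ge0\}$. If
$\varphi w$ has an interior maximum in this region, then there
\[
 0\ge\nabla^2(\varphi w)(W,W)\ge w-\varphi\,g(W,W)
\]
by \eqref{eq:hess}, so $w\le C$. Otherwise the maximum is attained on $LD$. This proves (b) for
$1\le|\tau|\le1+\delta$, and completes (a).

The same sign of $\Gamma^v_{uu}$ shows that the part of a cap outside $\{|\tau|<1+\ep\}$ has convex boundary
for $0<\ep\le\delta$. Take $\ep=\delta$, and cut this part into a disc along geodesic arcs with endpoints on
its boundary. By \eqref{eq:hess} and the maximum principle, first on the arcs and then on the lifts of the
disc, $U_a$ is bounded by the positive parts of its values on $\{|\tau|=1+\delta\}$. This proves (b).
\end{proof}

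\begin{lemma}\label{lem:strip}
For each component of $\{|\tau|<1+\delta\}$ in $\hat\Sigma$, there are $A_j\in\GG$ such that a subsequence of
$A_jf_j$ converges smoothly on it to an immersion with $h>0$.
\end{lemma}

\begin{proof}
Let $X$ be a compact subset with interior points. Apply Lemma~\ref{lem:harnack}(a) with $a=f_j(x_0)$, and then
with $a=f_j(y)$. This bounds $U(f_j(x),f_j(y))$ for $x,y\in X$. Choose $v_1,\dots,v_4\in f_j(X)$ with maximal
volume, so that every point of $f_j(X)$ is a combination of them with coefficients in $[-1,1]$. Their Gram
matrix is bounded. Diagonalizing it by an orthogonal matrix, we find a bounded basis with the same Gram matrix.
So $A_jf_j$ is bounded on $X$ for some $A_j\in\GG$, and Proposition~\ref{prop:local} applies. The limit spans
$V$ on every open set, so the choices of $A_j$ for overlapping sets $X$ differ by bounded sequences.
\end{proof}

\subsection{Timelike and spacelike distances}

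Timelike segments in $\Omega_j$ are shorter than $\pi$. We now show this uniformly.

\begin{lemma}\label{lem:antipodal}
There is $\ep\in(0,\pi/2)$ such that $U\ge-\cos\ep$ on $\Omega_j\times\Omega_j$ for all $j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:proper} the minimum of $U$ is attained. Suppose that it equals $\cos t_j$, with $t_j\to\pi$
along a subsequence. The segment between the two minimizing points is timelike and orthogonal to the boundary.
So they are $f_j(x_j)$, with $x_j$ in a cap, and
\[
 a_j=\cos t_j\,f_j(x_j)-\sin t_j\,n_j(x_j)/\sqrt\lambda .
\]
At $x_j$ we have $0\le\nabla^2U_{a_j}=\cos t_j\,g_j+\sin t_j\,h_j/\sqrt\lambda$. Hence
$k^2\ge\lambda^2\cot^2t_j$ there. Moving by $\Gamma$, we may therefore assume that $x_j$ converges to a
lightlike point $x$.

The point $-n_j(x_j)/\sqrt\lambda$ lies on the segment, so $\inner{n_j(y)}{n_j(x_j)}\le0$ for all $y$. In the
limit given by Lemma~\ref{lem:strip}, the function $y\mapsto\inner{n(y)}{n(x)}$ has the maximum $0$ at $x$. But
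its differential at $x$ is $-d\lambda/2\ne0$.
\end{proof}

The next lemma bounds the ambient distance by the intrinsic distances in the two caps. The idea is that a short
geodesic can span a long chord only by moving to time distance almost $\pi/2$ from it, and by
Lemma~\ref{lem:antipodal} this cannot happen on both sides.

\begin{lemma}\label{lem:chord}
Let $x,y$ be joined in the upper cap by a geodesic of length $\ell^+$, and $x',y'$ in the lower cap by one of
length $\ell^-$. Suppose that the segments from $f(x)$ to $f(x')$ and from $f(y)$ to $f(y')$ are past timelike.
If $U(f(x),f(y))=\cosh L$ with $L>0$, then
\[
 L\sin^2(\ep/2)\le\ell^++\ell^-+2\pi .
\]
\end{lemma}

\begin{proof}
Normalize so that $f(x)=1$ and $f(y)=\operatorname{diag}(e^L,e^{-L})$. Let $\sigma^+$ be the image of the upper
geodesic. Let $\sigma^-$ be the image of the lower one, joined to $f(x)$ and $f(y)$ by the two segments. For
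$\sigma=\sigma^\pm$, with unit speed, write
\[
 \sigma=\begin{pmatrix}\alpha&p\\-q&\beta\end{pmatrix},\qquad
 X=\sigma'\sigma^{-1}=\begin{pmatrix}X_0&X_1\\-X_2&-X_0\end{pmatrix}.
\]
Then $\alpha\beta+pq=1$ and
\[
 X_0=\alpha'\beta+p'q,\quad X_1=\alpha p'-p\alpha',\quad X_2=\beta q'-q\beta',\quad
 \inner XX=X_0^2-X_1X_2 .
\]
On a geodesic of a cap, \eqref{eq:gaussformula} gives $X'=-\lambda^{-1}h(\sigma',\sigma')N_L$. So $X_1$ and $X_2$
decrease on $\sigma^+$. On $\sigma^-$ they are negative on the first segment, increase on the geodesic, and are
positive on the last segment.

The rows of the matrices in $\Omega$ are non-zero and $\Omega$ is convex. So $\theta_1=\arg(\alpha+ip)$ and
$\theta_2=\arg(\beta+iq)$ are continuous on $\Omega$, with values in $(-\pi,\pi)$. They vanish at both ends of
$\sigma$, and $\theta_i'$ has the sign of $X_i$. Hence each $|\theta_i|$ first increases and then decreases, with
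$p,q\ge0$ on $\sigma^+$ and $p,q\le0$ on $\sigma^-$.

On the part $I$ of $\sigma$ where $\alpha,\beta>0$, write $\alpha=e^r\cos t$ and $\beta=e^{-r}\cos t$, with
$0\le t<\pi/2$. Then $\tan^2t=\tan\theta_1\tan\theta_2$. Where $X_1X_2>0$, the inequality of the means gives
\[
 \sqrt{X_1X_2}=\cos^2t\,\sqrt{(\tan\theta_1)'(\tan\theta_2)'}\le\cos^2t\,|(\tan t)'|=|t'| .
\]
This part of $I$ consists of an initial and a final interval, and $t$ is monotone on each. Also
$|X_0|\le1+\sqrt{(X_1X_2)_+}$ on the geodesic, and $|X_0|\le\sqrt{X_1X_2}$ on the timelike segments. Therefore
$\int_I|X_0|\le\ell^\pm+\pi$. Using $N_R$ and the columns, we get the same bound for the diagonal entry
$\tilde X_0=\beta\alpha'+pq'$ of $\sigma^{-1}\sigma'$. Since
$X_0+\tilde X_0=\beta\alpha'-\alpha\beta'=2r'\cos^2t$, we conclude that
\begin{equation}\label{eq:dr}
 \int_I\cos^2t\,|dr|\le\ell^\pm+\pi .
\end{equation}

Fix $r_0\in(0,L)$. Each $\sigma^\pm$ meets the plane $e^{-r_0}\alpha=e^{r_0}\beta$ at a point $z^\pm$. Suppose that
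this common value is less than $\sin(\ep/2)$ at both points. Slide them in $\Omega$ towards the point
$\operatorname{diag}(e^{r_0},e^{-r_0})$ of the chord, until the value at both is the same number
$s\in(0,\sin(\ep/2))$. Then $p^\pm q^\pm=1-s^2$, and the signs of $p^\pm,q^\pm$ give
\[
 U(z^+,z^-)=s^2+\tfrac12(p^+q^-+q^+p^-)\le2s^2-1<-\cos\ep .
\]
This contradicts Lemma~\ref{lem:antipodal}. So for every $r_0\in(0,L)$, one of the two curves passes through a
point of $I$ with $r=r_0$ and $\cos t\ge\sin(\ep/2)$. Now \eqref{eq:dr} gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $x,y$ lie in a compact subset of the boundary of the upper cap. Follow the timelike curves $\vartheta={\rm const}$
to points $x',y'$ on the boundary of the lower cap. Since $U>-1$ on $\Omega_j$, the segments from $f_j(x)$ to
$f_j(x')$ and from $f_j(y)$ to $f_j(y')$ are past timelike. For fixed $j$, this remains true if the four points are
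pushed slightly into the caps. The caps are exhausted by domains with convex boundary, so the new points are joined
by geodesics of bounded length. Hence Lemma~\ref{lem:chord} bounds $U(f_j(x),f_j(y))$. By
Lemma~\ref{lem:harnack}(b), applied in each variable, this function is bounded for $x,y$ in any compact subset of the
closed upper cap.

Normalize $f_j$ by Lemma~\ref{lem:strip} for one strip. Then $f_j$ converges on an open subset of the upper cap, to a
limit which spans $V$. Hence $f_j$ is locally bounded on the whole upper cap. The normalization of
Lemma~\ref{lem:strip} for any other strip therefore differs from ours by a bounded sequence. So $f_j$ is locally
bounded near all the strips, and by Lemma~\ref{lem:harnack}(b) also on the lower cap. By
Proposition~\ref{prop:local}, a subsequence converges smoothly on $\hat\Sigma$. Equivariance forces $\rho_j$ to
converge too, and the limit is a convex pair by Lemma~\ref{lem:openclosed}.
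\end{proof}

\section{Infinitesimal rigidity}\label{sec:rigid}

Let $(\rho,f)$ be a convex pair. Choose an equivariant vector field $\zeta$ of $\HH$ along $f$ with $\inner n\zeta=1$.
Define a torsion free connection $\bar\nabla$ on $\Sigma$ by
$f_{ij}\equiv\bar\Gamma^k_{ij}f_k+h_{ij}\zeta$ modulo $f$. For a first order variation $(\dot\rho,\dot f)$ among
equivariant maps, put $\omega=\inner{\dot f}{df}$ and $w=\inner{\dot f}\zeta$. These determine $\dot f$, and
\begin{equation}\label{eq:linear}
 \tfrac12\dot g=\operatorname{sym}\bar\nabla\omega-w\,h .
\end{equation}
In an isothermal coordinate of $h$, write $\omega=\upsilon\,d\bar z+\bar\upsilon\,dz$. The $h$-trace free part of
\eqref{eq:linear} has the form $\upsilon_{\bar z}+A\upsilon+B\bar\upsilon$. So it is a real Cauchy--Riemann operator on
the tangent bundle, also across $LD$. By the similarity principle \cite{Vekua}, if $\dot g=0$ and $\omega\not\equiv0$,
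then the zeros of $\omega$ are isolated and have positive index.

\subsection{The kernel}

\begin{theorem}\label{thm:infinitesimal}
Every first order variation of a convex pair with $\dot g=0$ is induced by a Killing field of $\HH$.
\end{theorem}

\begin{proof}
We show that if $\omega$ vanishes at three points, then $\omega\equiv0$. In that case $w=0$, and so $\dot f=0$ and
$\dot\rho=0$. Thus the space of solutions has dimension at most $6=\dim\GG$, which proves the theorem. If $\Gamma$ is
trivial, the claim follows from the Poincar\'e--Hopf theorem. Assume that $\Gamma$ is infinite.

For a Killing field $Y=(Y_L,Y_R)$ put $\omega_Y=\inner{Y_Lf-fY_R}{df}$. Let $\theta_L=\omega_{(J,0)}$ and
$\theta_R=\omega_{(0,J)}$. The form $\theta_L$ vanishes exactly where $N_L$ is proportional to $J$. By
Lemma~\ref{lem:gauss}, it has one non-degenerate zero in each cap. So its total index is $2$.

Cut $\Sigma$ along meridians to obtain a compact fundamental domain $P\subset\hat\Sigma$. Let $\gamma\to\xi$ and
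$\gamma^{-1}\to\eta$, and put $e_L=|\rho_L(\gamma)|^2$ and $e_R=|\rho_R(\gamma)|^2$. By Fact~\ref{fact}(a), on $P$ we
have
\[
 e_L^{-1}\gamma^*\theta_L\to\inner{Nf}{df},\qquad e_R^{-1}\gamma^*\theta_R\to\inner{fN'}{df},
\]
where $N,N'$ are non-zero nilpotent matrices with images $\eta_L,\eta_R$. The tangent vectors $Nf$ and $fN'$ of $\HH$ are
both orthogonal to $\hat\eta$. They are independent, because $f\eta_R\ne\eta_L$ by \eqref{eq:signs}. Their span does not
contain $n$, because $\inner n{\hat\eta}\ne0$. So the two limit forms are independent at each point of $P$. By
compactness, for all long $\gamma$ and all $c_L,c_R\in\R$,
\begin{equation}\label{eq:independent}
 |c_L\gamma^*\theta_L+c_R\gamma^*\theta_R|\ge c\,(|c_L|e_L+|c_R|e_R)\quad\text{on }P .
\end{equation}

Equivariance gives $\gamma^*\omega=\omega+\omega_{Y(\gamma)}$, where $Y(\gamma)=\rho(\gamma)^{-1}\dot\rho(\gamma)$. Write the
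vector field of Fact~\ref{fact}(c) for $\dot\rho_L$ as $\mathsf v_LJ$, where $J$ is the rotation field of $\R P^1$ and
$\mathsf v_L$ is a function. Then
\[
 Y_L(\gamma)=(\mathsf v_L\circ\rho_L(\gamma))\,\rho_L(\gamma)^*J-\mathsf v_LJ .
\]
An element of $\mathfrak{sl}(2,\R)$ is determined by its values at three points of $\R P^1$. Evaluating at three points
other than $\eta_L$, we obtain $Y_L(\gamma)=\mathsf v_L(\xi_L)\,\rho_L(\gamma)^*J+o(e_L)$. The same holds on the right. Hence
\begin{equation}\label{eq:asymptotic}
 \gamma^*\omega=\mathsf v_L(\xi_L)\,\gamma^*\theta_L+\mathsf v_R(\xi_R)\,\gamma^*\theta_R+o(e_L+e_R)\quad\text{on }P .
\end{equation}

By Fact~\ref{fact}(b) and (c), the images of the limit sets under $\mathsf v_L$ and $\mathsf v_R$ have measure zero. So there are
arbitrarily small $s_L,s_R$ such that $\mathsf v_L+s_L$ and $\mathsf v_R+s_R$ have no zeros on the limit sets. Put
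$\omega'=\omega+s_L\theta_L+s_R\theta_R$. By \eqref{eq:independent} and \eqref{eq:asymptotic}, on each sufficiently distant tile
$\gamma P$ the form $\omega'$ is homotopic, through forms without zeros, to a non-zero constant combination of $\theta_L$ and
$\theta_R$. Rotating the pair of constants, we see that it is homotopic in the same way to $\theta_L$.

Each boundary circle of the compact surface $\bigcup_{|\gamma|\le R}\gamma P$ lies in a single tile. So for large $R$ the total
index of $\omega'$ on this surface equals that of $\theta_L$, which is $2$. Suppose that $\omega\not\equiv0$ has three zeros. For
small $s_L,s_R$, the zeros of $\omega'$ near them have total index at least $3$. All its other zeros have positive index, so we
have a contradiction.
\end{proof}

\subsection{Local solvability}

\begin{proposition}\label{prop:open}
Let $(\rho_0,f_0)$ be a convex pair with metric $g_0\in\mathcal E$. Every $g\in\mathcal E$ near $g_0$ is induced by a convex pair
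near $(\rho_0,f_0)$ in the $C^{4,\alpha}$ topology. Among nearby pairs it is unique up to congruence, and its class depends
continuously on $g$.
\end{proposition}

\begin{proof}
Since $\Gamma$ is free, $\operatorname{Hom}(\Gamma,\GG)$ is a manifold of dimension $6(1-\chi(S))$. The pairs $(\rho,f)$, with $f$
equivariant and of class $C^{4,\alpha}$, form a Banach manifold $\mathcal B$. Let $\mathcal Y$ be the Banach space of symmetric
$2$-tensors $q\in C^{3,\alpha}$ on $\Sigma$ such that, in a finite atlas,
\[
 \mathcal Cq:=\partial_2^2q_{11}-2\partial_1\partial_2q_{12}+\partial_1^2q_{22}\in C^{2,\alpha}.
\]
We have $\mathcal C\inner{df}{df}=2\inner{f_{12}}{f_{12}}-2\inner{f_{11}}{f_{22}}$. So the induced metric defines a smooth map
$\mathcal M:\mathcal B\to\mathcal Y$.

For $\dot\rho=0$, its differential at $(\rho_0,f_0)$ is given by \eqref{eq:linear}, with arbitrary $\omega,w\in C^{4,\alpha}$ on
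$\Sigma$. Suppose that $q\in\mathcal Y$ has the same trace free part as $\operatorname{sym}\bar\nabla\omega$. The difference is
$wh\in\mathcal Y$, for some $w\in C^{3,\alpha}$. The operator $w\mapsto\mathcal C(wh)$ is elliptic, so $w\in C^{4,\alpha}$. Hence
\eqref{eq:linear} has the same kernel and cokernel as its trace free part. By the Riemann--Roch theorem, it is Fredholm of index
$3\chi(\Sigma)=6\chi(S)$. Allowing $\rho$ to vary, we find that $d\mathcal M$ has index $6$. By
Theorem~\ref{thm:infinitesimal} it is surjective. The implicit function theorem now shows that $\mathcal M$ is a submersion near
$(\rho_0,f_0)$, whose fibers are locally the orbits of $\GG$.

A nearby solution has $h>0$. If $g\in\mathcal E$, it satisfies the system \eqref{eq:system}, whose coefficients are smooth. So $\Xi$
and $\mathcal F$ are smooth in isothermal coordinates of $h$, and therefore $f$ is smooth. It satisfies \eqref{eq:C} by
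Lemma~\ref{lem:openclosed}.
\end{proof}

\section{The realization theorem}\label{sec:proof}

It remains to find one convex pair, and to connect any two.

\subsection{Invariant convex domains}

A \emph{domain} for an admissible $\rho$ is an invariant convex set $\Omega\subset\mathcal D\cap\HH$ such that $\Omega/\Gamma$ is a
strictly convex anti-de Sitter manifold. Since $\Gamma$ is free, Lemma~\ref{lem:gauss} shows that its boundary is not spacelike. By
Theorem~\ref{thm:B}, the boundary is given by a convex pair for the surface uniformized by $\rho_L$.

\begin{lemma}\label{lem:domains}
Every admissible $\rho$ has a domain, and any two domains for $\rho$ are joined by a piecewise smooth path of domains.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma$ is trivial. Interpolating between convex defining functions in an affine chart, we deform any domain inside
itself to a small ellipsoid. Small ellipsoids can be moved to one another.

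Now let $\Gamma$ be infinite. Let $\mathcal K$ be the closed convex cone generated by $\Lambda$, and put $\Omega_*=\mathcal K\cap\HH$.
This set lies in $\mathcal D$, and it is cocompact by Lemma~\ref{lem:proper}. Take any invariant cocompact closed neighborhood $W$ of
$\Omega_*$ in $\mathcal D\cap\HH$, and fix $p\in\Omega_*$. For $x\in\mathcal D$ put
\[
 \Psi(x)=\Bigl(\sum_\gamma U(p,\rho(\gamma)x)^{-s}\Bigr)^{-1/s},\qquad
 \Phi(x)=\sum_\gamma\int_{\mathcal D}\inner b{\rho(\gamma)x}_+\,\mu(b)\,db .
\]
Here $s$ is large, $\mu\ge0$ is smooth with compact support in $\mathcal D$, and $\{\mu>0\}$ is connected and contains $p$. By
Lemma~\ref{lem:proper} and Fact~\ref{fact}(b), the first sum converges with all derivatives, and the second is locally finite. Both
functions are smooth, invariant and homogeneous of degree one. The function $\Psi$ is positive and concave, while $\Phi$ is convex and
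vanishes on $\Omega_*$. If $\Phi(x)>0$, then some hyperplane $(\rho(\gamma)x)^\perp$ meets $\{\mu>0\}$. So the Hessian of $\Phi$ at $x$
is positive definite modulo the radial direction.

For each $x\notin\mathcal K$ there is $b\in\mathcal D$ with $\inner bx>0$. So we can choose $\mu$ with $\Phi>0$ on $\partial W$. For small
$\delta>0$, the convex function $F=\Phi-\delta\Psi$ is negative on $\Omega_*$ and positive on $\partial W$. Then
$\Omega'=\{F\le0\}\cap\HH$ is a domain contained in $W$.

By \eqref{eq:signs}, any domain $\Omega$ contains $\Omega_*$ in its interior. It therefore suffices to join $\Omega$ to $\Omega'$ when $W$
lies in the interior of $\Omega$. Let $d$ be an invariant defining function of $\partial\Omega$, negative inside. Since $h>0$, the
homogeneous extension of $e^{Rd}-1$ is convex near $\partial\Omega$ for large $R$. Take a homogeneous regularized maximum of it and
$-\delta'\Psi$, with $\delta'$ small. This gives a smooth invariant convex function $F_0$ on $\R_+\Omega$, which is negative inside and is a
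defining function of the boundary. The sets $\{(1-t)F_0+tF\le0\}\cap\Omega$ form the required path. Indeed, for $t>0$ we have $F\ge0$, and
hence $\Phi>0$, on their boundaries.
\end{proof}

\begin{proposition}\label{prop:connected}
Convex pairs with metric in $\mathcal E$ exist, and any two are joined by a path of such pairs, up to congruence.
\end{proposition}

\begin{proof}
Let $\sigma$ be a Schottky representation uniformizing $S$. Its action on $V$ by conjugation is admissible, with $\hat\xi$ the future
nilpotent matrices. So existence follows from Lemmas~\ref{lem:domains} and~\ref{lem:time}.

Let $(\rho_0,f_0)$ and $(\rho_1,f_1)$ be given. The Gauss maps induce the same markings and orientations for both. By
Fact~\ref{fact}(d), their left components can be joined through Schottky representations, and so can their right components. Lift this
path to $\GG$, starting at $\rho_0$, and continue the vectors $\hat\xi$ along it. Admissibility is preserved, since
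$\inner{\hat\xi}{\hat\eta}$ never vanishes for $\xi\ne\eta$. At the end, the signs of the $\hat\xi$ agree with those for $f_1$ up to a common
sign, which we remove by applying $-1\in\GG$. The lift then ends at $\rho_1$, because it preserves these signs.

Each $\rho_t$ has a domain. By Lemma~\ref{lem:openclosed} and Proposition~\ref{prop:domain}, an equivariant deformation of its boundary
gives domains for all nearby parameters. Using Lemma~\ref{lem:domains} on the overlaps, we obtain a piecewise smooth path of domains from
$\Omega_0$ to $\Omega_1$. The time functions of a strip which increase to the future form a convex set, and they persist under small
deformations. So we can choose them along the path, equal to the given ones at the ends. Trivialize the family of boundaries so as to preserve
the lightlike sets and these functions. This joins $f_0$ to $f_1\circ\chi$ through convex pairs with metrics in $\mathcal E$. Here $\chi$ is a
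diffeomorphism of $\hat\Sigma$ which commutes with $\Gamma$ and preserves the orientation, each cap, and $\tau$ on the strips.

It remains to deform $\chi$ to the identity through such maps. On each closed cap of $\Sigma$ it is homotopic to the identity, hence isotopic to
it \cite{Epstein}. The lifted isotopy ends at a central element of $\Gamma$. This is trivial unless $S$ is an annulus, in which case a rotation
removes it. Extend the isotopies over the strips, preserving $\tau$. Then $\chi$ is the identity on the caps of $\hat\Sigma$. If $S$ is not a
disc, each strip of $\hat\Sigma$ is $\R\times(-1,1)$, and $\chi$ has the form $(\vartheta,\tau)\mapsto(\chi_1(\vartheta,\tau),\tau)$ on it.
Linear interpolation between $\chi_1$ and $\vartheta$ finishes the isotopy. If $S$ is a disc, we first untwist the annulus by rotating one cap,
and then argue in the same way.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

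Necessity was shown in Section~\ref{sec:convex}. By Lemma~\ref{lem:time} and Proposition~\ref{prop:domain}, it remains to show that each
$g\in\mathcal E$ is induced by exactly one congruence class of convex pairs.

Let $g_s$ be a continuous family in $\mathcal E$, parametrized by a closed interval or disc. Consider the space of all $(s,[\rho,f])$ such that
$(\rho,f)$ is a convex pair with metric $g_s$. It is Hausdorff, because $\GG$ acts properly on pairs whose values span $V$. Its projection to
the parameter space is a local homeomorphism by Proposition~\ref{prop:open}, and it is proper by Theorem~\ref{thm:compact}. So it is a finite
covering of a simply connected space, and hence a trivial covering.

By Proposition~\ref{prop:connected}, some metric in $\mathcal E$ is realized. By Proposition~\ref{prop:contract}, it is joined to $g$ by a path
in $\mathcal E$. Lifting this path proves existence.

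If two convex pairs induce $g$, join them by Proposition~\ref{prop:connected}. The induced metrics form a loop in $\mathcal E$, which extends to a
disc by Proposition~\ref{prop:contract}. The covering over this disc is trivial, so every lift of the loop is closed. Hence the two pairs are
congruent. \qed

\end{document}
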